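\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\bC}{{\mathbf C}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\HT}{{\mathrm{HT}}}
\newcommand{\HH}{{\mathrm{HH}}}
\newcommand{\Aut}{{\mathrm{Aut}}}
\newcommand{\w}[1]{{\mathsf{#1}}}
\newcommand{\wt}[1]{{\widetilde{#1}}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{voi}[thm]{}

\begin{document}

\title[$K$-equivalence and derived equivalence]{$K$-equivalent smooth projective varieties which are not derived equivalent}
\author{Claude}
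\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
\label{S:intro}

In 1995 A. Bondal and D. Orlov discovered that the simplest flops of a smooth projective variety $X$ do not change its bounded derived category of coherent sheaves $D(X)$ (\cite{BO1}). A flop is an instance of a more general relation. Two smooth projective complex varieties $X$ and $X'$ are {\it $K$-equivalent} if there are a smooth projective variety $Y$ and birational morphisms $p:Y \to X$, $q:Y \to X'$ with $p^*K_X \sim q^*K_{X'}$. Such varieties have much in common. By a theorem of Kontsevich their Hodge numbers agree, and so do their integral cohomology groups (\cite{SS}).

It is then natural to expect that {\it $K$-equivalent smooth projective varieties have equivalent derived categories}. This was conjectured by Bondal and Orlov (\cite{BO2}, Conjecture 4.4) and by Y. Kawamata (\cite{K1}, Conjecture 1.2), and it is known as the {\it $D$-equivalence conjecture}. It is true in dimension three (\cite{Br}, \cite{K1}), for toroidal flops (\cite{K2}), for many wall crossings in geometric invariant theory (\cite{HL}, \cite{BFK}), and for hyperk\"ahler varieties of $K3^{[n]}$ or generalized Kummer type (\cite{MSYZ}, \cite{DWZ}). See \cite{K4} for a survey.

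A companion conjecture says that an inequality $p^*K_X \le q^*K_{X'}$ should give a fully faithful functor $D(X) \to D(X')$. It was recently disproved by N. Zhang and S. Zhang (\cite{ZZ}). In their examples the inequality is strict, so they leave the $D$-equivalence conjecture untouched.

In this paper we show that the $D$-equivalence conjecture is false. More precisely, we have:

\begin{thm}
\label{T:main}
There are $K$-equivalent smooth projective toric varieties $X$ and $X'$ over $\bC$ such that $D(X)$ and $D(X')$ are not equivalent. Moreover, given $r \ge 2$, in every sufficiently large dimension there are $r$ smooth projective toric varieties which are pairwise $K$-equivalent, and no two of which are derived equivalent.
\end{thm}

This contradicts a published statement. In \cite{K3} it is asserted that every toric $K$-equivalence is a composition of flops, and the conjecture for toric varieties is deduced from this. One step of that argument is incorrect. In \ref{V:kaw} we identify the step and give an elementary counterexample to it.

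Let us describe the proof. A derived equivalence preserves the algebra $\bigoplus H^q(X,\ext^p \cT_X)$ of polyvector fields. For the toric varieties that we use, it can be adjusted so as to preserve the grading of this algebra by characters of the torus as well (section \ref{S:DI}). We find two characters whose weight spaces have non-zero product on $X$ and zero product on $X'$. This product is governed by a topological property of a fan whose rays have been divided into three colors. A fan with this property is called {\it linked} (section \ref{S:CF}).

In section \ref{S:TF} we write down two quasi-projective simplicial fans, on the same thirteen vectors and with the same support, of which exactly one is linked. They are singular, and an arbitrary resolution would create rays to which no color can be assigned. In section \ref{S:SS} we resolve both fans with control on the position of all new rays. We use a base change, as in the proof of semistable reduction in \cite{KKMS}, together with a bound on the resolution which does not depend on the degree of the base change. After completing the fans we get two smooth projective varieties, which need not be $K$-equivalent. In section \ref{S:TV} we correct their canonical classes by repeating each homogeneous coordinate a suitable number of times. The product is computed in section \ref{S:PF}, and Theorem \ref{T:main} is proved in section \ref{S:PM}.

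Two general lemmas on fans are proved in an appendix (section \ref{S:A}).

\section{Derived invariants}
\label{S:DI}

\begin{voi}
\label{V:conv}
{\it Terminology and conventions.} Varieties are defined over $\bC$, and equivalences of derived categories are $\bC$-linear and exact. For toric varieties we follow \cite{CLS}. Fans are finite and rational, and $|\Sigma|$ is the support of the fan $\Sigma$. The {\it generators} of a fan, or of a cone, are the primitive lattice vectors on its rays. A function on $|\Sigma|$ is {\it $\Sigma$-linear} if it is linear on each cone. A simplicial fan is also regarded as a simplicial complex, whose vertices are the rays. The join of complexes is denoted by $*$. Reduced cohomology $\wt H^*$ has complex coefficients, and $\wt H^{-1}(\{\emptyset\})=\bC$.

A fan is called smooth, projective or quasi-projective if its toric variety is. Star subdivisions preserve the last two properties. Let $h$ be a rational valued function on a finite set of rational vectors contained in an open half space. An {\it $h$-cell} is a subset defined by an equation $h+m=0$, where $m$ is a linear form such that $h+m \ge 0$ on the whole set. The $h$-cells span the cones of a quasi-projective fan (\cite{CLS}, \S\S 7.2 and 15.2).

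For a smooth projective variety $X$ we write
$$\HT(X)=\bigoplus_{p,q} H^q(X,\ext^p\cT_X), \qquad \HH(X)={\mathrm{Ext}}^*_{X\times X}(\delta_*\cO_X,\delta_*\cO_X),$$
where $\delta$ is the diagonal. These are algebras, under the cup and the Yoneda product. If a torus acts on $X$, then $\HT(X)_a$ is the part of weight $a$.
\end{voi}

\begin{voi}
\label{V:known}
We shall use the following results. Let $X$, $X'$ be smooth projective varieties, and $\Phi:D(X) \to D(X')$ an equivalence.

\smallskip
(a) (Orlov; see \cite{Or}, \S 2.1, or \cite{Hu}, Theorem 5.14 and the proof of Proposition 6.1.) The functor $\Phi$ is given by a kernel $\cP \in D(X \times X')$, unique up to isomorphism. Convolution with $\cP$ and with the kernel of $\Phi^{-1}$ is an equivalence $\Phi^{\sharp}:D(X \times X) \to D(X' \times X')$, and $\Phi^{\sharp}(\delta_*\omega_X^k) \cong \delta_*\omega_{X'}^k$ for all $k \in \bZ$.

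\smallskip
(b) (Rouquier; see \cite{Ro}, Th\'eor\`eme 4.18, and \cite{PS}, Lemma 3.1.) Suppose that ${\mathrm{Pic}}^0(X)$ and ${\mathrm{Pic}}^0(X')$ are trivial. Then there is an isomorphism of algebraic groups $F:\Aut^0(X) \to \Aut^0(X')$, characterized by $(g \times F(g))^*\cP \cong \cP$.

\smallskip
(c) (Kontsevich; see \cite{CV}, Corollary 1.5 and the lines after it.) The Hochschild--Kostant--Rosenberg map, composed with contraction by the square root of the Todd class, is an isomorphism of algebras $\HT(X) \to \HH(X)$. Being canonical, it commutes with the automorphisms of $X$.
\end{voi}

\begin{pro}
\label{P:rigid}
Let $X$ and $X'$ be smooth projective toric varieties with the same torus $T$, whose fans have the same rays. Divide the invariant prime divisors into classes according to linear equivalence. Assume that each class has at least two elements, and that no two classes have the same number of elements. If $D(X)$ and $D(X')$ are equivalent, then there is a $T$-equivariant isomorphism of algebras $\HT(X) \cong \HT(X')$.
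\end{pro}

\begin{proof}
For a generator $e$, let $D_e$ be the corresponding divisor. If $e \ne e'$, then $D_e \sim D_{e'}$ if and only if
\begin{equation}
\tag{1}
\text{some character is $-1$ at $e$, $1$ at $e'$, and $0$ at the other generators.}
\end{equation}
In particular the classes are the same for $X$ and $X'$.

Let $\Phi$ and $F$ be as in \ref{V:known}. The groups $\Aut^0(X)$ and $\Aut^0(X')$ are linear, and $T$ is a maximal torus of each (\cite{Cox}, \S 4). Composing $\Phi$ with an automorphism of $X'$ changes $F$ by the corresponding conjugation. So we may assume $F(T)=T$.

By \ref{V:known} (b) we have $\Phi^{\sharp}\circ (g \times g)^* \cong (F(g) \times F(g))^*\circ\Phi^{\sharp}$. By \ref{V:known} (a), the functor $\Phi^{\sharp}$ induces an isomorphism of algebras $\theta:\HH(X) \to \HH(X')$ and linear isomorphisms
$$\theta_k: H^0(X,\omega_X^{-k})={\mathrm{Hom}}(\delta_*\cO_X,\delta_*\omega_X^{-k}) \longrightarrow H^0(X',\omega_{X'}^{-k}).$$
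The only automorphisms of the sheaves $\delta_*\omega^k$ are scalars. Hence $\theta_k$ intertwines the actions of $g$ and $F(g)$ up to a scalar $c_k(g)$. The map $\theta$ intertwines them exactly, because conjugation by a scalar is trivial. If we apply $\theta_k$ to a weight vector we get a weight vector, and this shows that $c_k$ is a character on $T$.

Let $\Pi$ be the polytope of real characters $a$ with $a(e) \ge -1$ for all generators $e$. Choose $k>0$ such that $k\Pi$ has integral vertices. For both varieties, $k\Pi$ is the convex hull of the weights of $H^0(\omega^{-k})$. Therefore $F$ carries $k\Pi$ to a translate of itself, and so it permutes the primitive inner normals of the facets. Each generator $e$ is such a normal, since a character as in (1) is a point of $\Pi$ where only the inequality for $e$ is an equality. Thus $F$ permutes the generators. By (1) it permutes the classes, and it fixes each class because their cardinalities are different.

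A permutation of the homogeneous coordinates which preserves their degrees defines an automorphism of $X'$ normalizing $T$. After composing $\Phi$ with one of these, $F$ fixes every generator, so it is the identity on $T$. Then $\theta$ is $T$-equivariant, and we conclude by \ref{V:known} (c).
\end{proof}

\section{Colored fans}
\label{S:CF}

\begin{Def}
\label{D:linked}
A simplicial complex $\Sigma$ is {\it colored} if each vertex has been assigned a color in $\bZ/3=\{0,1,2\}$. We denote by $\Sigma_1$, $\Sigma_2$ and $\Sigma_{12}$ the full subcomplexes on the vertices of color $1$, of color $2$, and of color $1$ or $2$. We say that $\Sigma$ is {\it linked} if the restriction map
$$\wt H^*(\Sigma_1 * \Sigma_2) \longrightarrow \wt H^*(\Sigma_{12})$$
is not zero.

We say that real functions $L_0,L_1,L_2$ {\it color} a set of vectors if, at each of these vectors, one of the functions is negative, the other two are positive, and $L_0+L_1+L_2$ is positive. The color of the vector is then the index of the negative function.
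\end{Def}

The next two sections are devoted to the proof of the following result.

\begin{thm}
\label{T:fans}
There are a lattice $N$, with dual $M$, smooth projective fans $\Sigma$ and $\Sigma'$ in $N_{\bR}$, and functions $L_0,L_1,L_2$ on $N_{\bR}$ with the following properties. Let $\varphi=L_0+L_1+L_2$, and let $R$ be the set formed by the generators of $\Sigma$, those of $\Sigma'$, and the doubles of all these vectors. Then:

(a) each $L_j$ is both $\Sigma$-linear and $\Sigma'$-linear, and the functions $L_1-\varphi$ and $L_2-\varphi$ belong to $M$;

(b) the $L_j$ take integral values on $R$, and they color $R$;

(c) the integers $\varphi(\rho)$, $\rho \in R$, are distinct and at least $2$;

(d) $\Sigma$ is linked and $\Sigma'$ is not.
\end{thm}

We shall need to know when a subdivision preserves the property of being linked.

\begin{lem}
\label{L:subdiv}
Let $\Gamma$ and $\wt\Gamma$ be colored simplicial fans, $\wt\Gamma$ being a subdivision of $\Gamma$. Suppose that for each $I=1,2,12$ there is a convex set $U_I$, stable under positive scalars and not containing $0$, such that in both fans:

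(i) the generators in $U_I$ are exactly those whose color occurs in $I$;

(ii) a cone which meets $U_I$ has a generator in $U_I$.

\noindent Then $\Gamma$ is linked if and only if $\wt\Gamma$ is linked.
\end{lem}

\begin{proof}
Write a point $x \in |\Gamma| \cap U_I$ as a non-negative combination of the generators of a cone of $\Gamma$, and let $x_I$ be the sum of the terms whose color occurs in $I$. By (i) and (ii) we have $x_I \in U_I$. Moving $x$ along the segment to $x_I$ retracts $|\Gamma| \cap U_I$ onto $|\Gamma_I| \setminus 0$. In the same way it retracts onto $|\wt\Gamma_I| \setminus 0$.

Let $x$ be a generator of $\wt\Gamma$ of color $j \in \{1,2\}$. By (ii), the smallest cone of $\Gamma$ containing $x$ has a generator of color $j$; choose one and call it $\pi(x)$. This defines simplicial maps $\pi:\wt\Gamma_I \to \Gamma_I$. For every $x \in |\wt\Gamma_I| \setminus 0$ the segment from $x$ to $\pi(x)$ lies in $|\Gamma| \cap U_I$. So the three maps are homotopy equivalences, and so is the induced map $\wt\Gamma_1 * \wt\Gamma_2 \to \Gamma_1 * \Gamma_2$. The latter restricts to $\pi:\wt\Gamma_{12} \to \Gamma_{12}$, whence the lemma.
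\end{proof}

\section{Two fans with the same support}
\label{S:TF}

\begin{voi}
\label{V:vectors}
{\it Twelve vectors.} In this section the indices $j,k$ are in $\bZ/3$. Let $V_0=\bQ^4 \oplus \bQ^2$. Denote by $\epsilon_0,\epsilon_1,\epsilon_2,\zeta$ the basis of $\bQ^4$, and by $t_0,t_1,t_2,z$ the corresponding coordinates. Let $e_0,e_1,e_2$ be vectors spanning $\bQ^2$, with $e_0+e_1+e_2=0$. For a rational number $s \ge 0$ put
$$p_j=s\epsilon_j+\epsilon_{j-1}+\zeta, \quad q_j=s\epsilon_j+\epsilon_{j+1}-\zeta, \quad p_j^{\pm}=p_j \pm e_j, \quad q_j^{\pm}=q_j \pm e_j.$$
We give the color $k$ to the four vectors $p_{k-1}^{\pm}$, $q_{k+1}^{\pm}$. If $s>0$, the coordinate $t_k$ vanishes at these and is positive at the other eight. We make the vectors of color $k$ into a cycle $S_k$, whose consecutive edges are
$$\w A=\{p^+,p^-\}, \quad \w C=\{p^-,q^+\}, \quad \w B=\{q^+,q^-\}, \quad \w D=\{q^-,p^+\},$$
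where $p=p_{k-1}$ and $q=q_{k+1}$. The join $S=S_0*S_1*S_2$ is a $5$-sphere. Its facets correspond to the $64$ words $w_0w_1w_2$ in the letters $\w A,\w B,\w C,\w D$, where $w_k$ is an edge of $S_k$.

The substitution $j \mapsto j+1$ defines a linear automorphism of $V_0$ which permutes the letters of each word cyclically. The linear involution $\iota$ which is $1$ on $\bQ^4$ and $-1$ on $\bQ^2$ interchanges the superscripts $+$ and $-$. On words it interchanges $\w C$ and $\w D$.

A word is called {\it positive} if it is a cyclic permutation of one of
\begin{equation}
\tag{1}
\w{CCC},\ \w{DCC},\ \w{ACC},\ \w{BCC},\ \w{ACD},\ \w{BDC},\ \w{CAA},\ \w{CBB},\ \w{CBA},
\end{equation}
and {\it negative} if its image under $\iota$ is positive. There are $25$ words of each kind. The remaining $14$ words are the eight which contain only $\w A$ and $\w B$, and the cyclic permutations of $\w{ABC}$ and $\w{ABD}$. In each of these $14$ words the six vectors are linearly dependent. In the first case, three differences lie in $\bQ^2$. In the second case the word contains, for some $j$, the four vectors of the relation
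\begin{equation}
\tag{2}
p_j^+ + q_j^- = p_j^- + q_j^+ .
\end{equation}

Finally we define $h(p_j^{\pm})=\pm 1$ and $h(q_j^{\pm})=\mp 1$. Note that $h \circ \iota=-h$.
\end{voi}

\begin{lem}
\label{L:cells}
For all sufficiently small $s \ge 0$, the six vectors of a positive word form a basis of $V_0$ and an $h$-cell.
\end{lem}

\begin{proof}
By symmetry we need only consider the nine words (1) of \ref{V:vectors}. It suffices to treat $s=0$. Indeed, a basis remains a basis for small $s$, the linear form $m$ which equals $-h$ on it varies continuously, and $h+m$ remains positive at the other six vectors.

For a linear form $m$ write $x_j=m(p_j)$, $y_j=m(q_j)$, $\xi_j=-m(e_j)$. When $s=0$, nine numbers arise in this way from a (unique) linear form if and only if
\begin{equation}
\tag{1}
\xi_0+\xi_1+\xi_2=0, \qquad x_0-y_1=x_1-y_2=x_2-y_0 .
\end{equation}
We have
$$(h+m)(p_j^{\pm})=x_j \pm (1-\xi_j), \qquad (h+m)(q_j^{\pm})=y_j \mp (1+\xi_j).$$
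In each row of the following table (1) holds, and $h+m$ vanishes at the six vectors of the word and is positive at the other six.
{\small
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c||l}
\text{word} & (\xi_0,\xi_1,\xi_2) & (x_0,x_1,x_2) & (y_0,y_1,y_2) & \text{homogeneous case}\\ \hline
\w{CCC} & (0,0,0) & (1,1,1) & (1,1,1) & c=\xi_0=\xi_1=\xi_2\\
\w{DCC} & (0,-2,2) & (1,3,1) & (1,1,3) & c=\xi_0=\xi_1-\xi_0=\xi_2-\xi_0\\
\w{ACC} & (-\frac12,-\frac12,1) & (\frac32,\frac32,0) & (\frac12,2,2) & \xi_2=0,\ c=-\xi_0=-\xi_1\\
\w{BCC} & (\frac12,-1,\frac12) & (\frac12,2,2) & (\frac32,0,\frac32) & \xi_1=0,\ c=-\xi_0=-\xi_2\\
\w{ACD} & (-\frac52,\frac32,1) & (\frac72,\frac12,0) & (\frac32,5,2) & \xi_2=0,\ c=\xi_0=\xi_1\\
\w{BDC} & (\frac52,-1,-\frac32) & (\frac32,2,5) & (\frac72,0,\frac12) & \xi_1=0,\ c=\xi_0=\xi_2\\
\w{CAA} & (1,1,-2) & (0,0,3) & (5,2,2) & \xi_0=\xi_1=c=0\\
\w{CBB} & (-1,2,-1) & (5,2,2) & (0,3,0) & \xi_0=\xi_2=c=0\\
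\w{CBA} & (0,1,-1) & (2,0,2) & (2,2,0) & \xi_1=\xi_2=c=0
\end{array}
$$
}

To see that the vectors of a word form a basis, suppose that $m$ itself vanishes on them. Let $c$ be the common value of the differences in (1). The letter $w_k$ imposes the following equations:
$$
\begin{array}{ll}
\w A:\ x_{k-1}=\xi_{k-1}=0, & \quad \w C:\ x_{k-1}=-\xi_{k-1},\ y_{k+1}=\xi_{k+1},\\
\w B:\ y_{k+1}=\xi_{k+1}=0, & \quad \w D:\ x_{k-1}=\xi_{k-1},\ y_{k+1}=-\xi_{k+1}.
\end{array}
$$
Substituting in (1) we get the last column of the table. Since $\sum \xi_j=0$, in all cases $c$ and the $\xi_j$ vanish. Then $x_{k-1}=y_k$, and this number is zero unless $w_{k-1}w_k=\w{AB}$, which does not happen in a positive word. So $m=0$.
\end{proof}

From now on we fix $s$, with $0<s<1$, for which Lemma \ref{L:cells} holds. The cones spanned by the positive words, with their faces, form a simplicial fan $\Delta$. Those spanned by the negative words, which are $(-h)$-cells, form the fan $\Delta'=\iota(\Delta)$.

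\begin{lem}
\label{L:support}
$|\Delta|=|\Delta'|$.
\end{lem}

\begin{proof}
Orient $S$ and $V_0$. Then each facet of $S$ has a determinant, whose sign is well defined. Suppose that two positive words are adjacent in $S$. Their cones lie on opposite sides of the common wall, because $\Delta$ is a fan. So their determinants have the same sign. The chains of adjacent words
$$\w{CCC}-\w{ACC}-\w{DCC}, \qquad \w{ACC}-\w{ACA}-\w{ACD}, \qquad \w{ACC}-\w{ACB},$$
$$\w{CCC}-\w{BCC}-\w{BBC}-\w{BDC},$$
and their cyclic permutations connect all the positive words. So we may assume that all of these have positive determinant.

The involution $\iota$ has determinant $1$ on $V_0$. It acts as a reflection on each of the three cycles $S_k$, so it reverses the orientation of $S$. Hence the negative words have negative determinant. The other words have determinant zero.

The twelve vectors lie in the half space $t_0+t_1+t_2>0$. So the natural map from $S$ to the sphere of directions in $V_0 \otimes \bR$ is defined and is not surjective, and it has degree zero. Thus a general direction lies in as many maximal cones of $\Delta$ as of $\Delta'$. Both supports are unions of closed cones of dimension six, so they coincide.
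\end{proof}

\begin{voi}
\label{V:v}
{\it A thirteenth vector.} Consider the edges $\alpha=\{p_0^+,q_0^-\}$ and $\alpha'=\iota(\alpha)=\{p_0^-,q_0^+\}$ of the $3$-sphere $S_1*S_2$. A word contains $\alpha$ if and only if $w_1w_2$ is one of $\w{AB}$, $\w{AD}$, $\w{DB}$, $\w{DD}$. No positive word ends in this way, while for each of the other twelve endings the word $\w Cw_1w_2$ is positive. Therefore $\Delta_{12}$ consists of the simplices of $S_1*S_2$ which do not contain $\alpha$. Likewise $\Delta'_{12}$ consists of those which do not contain $\alpha'$.

Let $W \subset \Delta_{12}$ be the boundary of the star of $\alpha$ in $S_1*S_2$. It is the boundary of an octahedron, whose pairs of opposite vertices are
$$(p_0^+,q_0^-), \qquad (p_0^-,q_2^-), \qquad (q_0^+,p_1^+).$$
The edge $\alpha'$ lies in two triangles of $W$, namely $\alpha' \cup \{p_0^+\}$ and $\alpha' \cup \{q_0^-\}$. Let $W'$ be obtained from $W$ by replacing $\alpha'$ and these triangles by $\alpha$, $\alpha \cup \{p_0^-\}$ and $\alpha \cup \{q_0^+\}$. Then $W' \subset \Delta'_{12}$. By relation (2) of \ref{V:vectors}, the fans $W$ and $W'$ have the same support.

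Let $V=V_0 \oplus \bQ v$, give the new vector $v$ the color $1$, and put
$$\Gamma=\Delta \cup (v*W), \qquad \Gamma'=\Delta' \cup (v*W').$$
Set $h(v)=0$. A positive word together with $v$ is an $h$-cell, and a negative word together with $v$ is a $(-h)$-cell. So $\Gamma$ and $\Gamma'$ are quasi-projective simplicial fans. By Lemma \ref{L:support}, $|\Gamma|=|\Gamma'|$.
\end{voi}

\begin{pro}
\label{P:linked}
The fan $\Gamma$ is linked, and $\Gamma'$ is not.
\end{pro}

\begin{proof}
We have $\Gamma_2=\Gamma'_2=S_2$. The complex $\Gamma_1=\Gamma'_1$ is the union of $S_1$ and the cone with apex $v$ over the path $p_0^-,p_0^+,q_2^-$. Let $r$ send $v$ to $p_0^+$ and fix the other vertices. Then $r:\Gamma_1 \to S_1$ is a simplicial homotopy equivalence, and so is $r:\Gamma_1*\Gamma_2 \to S_1*S_2$. Hence $\Gamma$ is linked if and only if $r:\Gamma_{12} \to S_1*S_2$ is non-zero on $H^3$, and similarly for $\Gamma'$.

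The complex $\Gamma_{12}=\Delta_{12} \cup (v*W)$ is the stellar subdivision of $S_1*S_2$ at the edge $\alpha$. The map $r$ sends the new vertex to an end of this edge, so it has degree one. On the other hand, no simplex of $\Gamma'_{12}$ contains $\alpha'$. Since $p_0^+ \notin \alpha'$, the same is true of $r(\Gamma'_{12})$. So $r:\Gamma'_{12} \to S_1*S_2$ is not surjective, and it is null-homotopic.
\end{proof}

\begin{voi}
\label{V:upper}
{\it Upper and lower vectors.} One more feature of this configuration is essential for the next section. Consider the linear forms
$$\lambda=st_0+(2-s)t_1-st_2+s(1-s)z, \qquad \lambda'=st_0-st_1+(2-s)t_2-s(1-s)z$$
on $V_0$, extended to $V$ by $\lambda(v)=0$ and $\lambda'(v)=1$. The form $\lambda$ vanishes at $p_0,q_1,q_2$. Its values at $q_0,p_2,p_1$ are the positive numbers
$$2(1-s+s^2), \qquad 2(1-s^2), \qquad 2s(2-s).$$
The form $\lambda'$ vanishes at $q_0,p_2,p_1$ and takes these same values at $p_0,q_1,q_2$.

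A non-zero vector of $|\Gamma|$ is called {\it upper} if $\lambda$ vanishes on it, and {\it lower} if $\lambda'$ does. Thus $p_0^{\pm},q_1^{\pm},q_2^{\pm},v$ are upper and $q_0^{\pm},p_1^{\pm},p_2^{\pm}$ are lower. In particular the vectors of color $1$ are upper, and those of color $2$ are lower. Every cone of $\Gamma$ or $\Gamma'$ is the direct sum of an upper face and a lower face.
\end{voi}

\section{Smooth subdivisions}
\label{S:SS}

In general the upper and lower faces of a cone do not span complementary sublattices. So we cannot expect to resolve $\Gamma$ using only upper and lower rays. We show that, for a suitable lattice, all the other rays can be kept very close to the lower hyperplane.

\begin{pro}
\label{P:smooth}
Given $\eta>0$, there are a lattice $N_1 \subset V$, a rational number $\kappa$ with $0<\kappa<\eta$, and fans $\wt\Gamma$, $\wt\Gamma'$, obtained from $\Gamma$, $\Gamma'$ by star subdivisions and smooth with respect to $N_1$, such that the form $\nu=\lambda'-\kappa\lambda$ is integral on $N_1$ and:

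(a) every generator of $\wt\Gamma$ or $\wt\Gamma'$ which is not upper satisfies $\nu \le 0$;

(b) the function $\mu=\max(\nu,0)$ is $\wt\Gamma$-linear and $\wt\Gamma'$-linear.
\end{pro}

\begin{proof}
We apply each of the following steps to both fans.

\smallskip
(i) {\it The upper cones.} For $x=p_0,q_1,q_2$ write $\bar x=x/\lambda'(x)$ and $\bar x^{\pm}=x^{\pm}/\lambda'(x)$. Choose a positive integer $k$ such that the three numbers $k/\lambda'(x)$ are integers. Let $H$ be the lattice in $\ker\lambda$ with basis
$$\bar p_0, \quad \bar q_1, \quad \bar q_2, \quad v, \quad e_0/k, \quad e_1/k.$$
The three segments $[\bar x^-,\bar x^+]$ have their ends in $H$, and they are parallel to $e_0,e_1,e_2$. Subdivide at all the points of $H$ on these segments. An upper cone, being simplicial, contained at most two of the three segments. Any two of the vectors $e_j/k$ form a basis of $H \cap \bQ^2$. Hence all the upper cones are now smooth, and $\lambda'=1$ at their generators.

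\smallskip
(ii) {\it Base change.} Choose $b \in V$ with $\lambda(b)=1$ and $\lambda'(b)=0$. For an integer $\ell \ge 1$ put $N(\ell)=H \oplus \bZ\,\ell b$. Given a cone of either fan, let $U$ and $U'$ be the linear spans of its upper and lower faces, and consider the finite group
$$Q(\ell)=\bigl(N(\ell) \cap (U \oplus U')\bigr)\big/\bigl((N(\ell) \cap U) \oplus (N(\ell) \cap U')\bigr).$$
The natural map $Q(\ell) \to Q(1)$ is injective. Indeed, let $y \in N(1) \cap U$ and $y' \in N(1) \cap U'$ be such that $y+y' \in N(\ell)$. Then $y \in H \subset N(\ell)$, and so $y' \in N(\ell)$ as well. Thus the orders of all the groups $Q(\ell)$ are bounded by an integer $d$ which {\it does not depend on $\ell$}. Now fix $\ell>7^d/\eta$, and put
$$N_1=N(\ell), \qquad \kappa=7^d/\ell.$$
The form $\nu$ is integral on $N_1$.

\smallskip
(iii) {\it Resolution.} By star subdivisions at lower vectors, make the lower cones smooth with respect to $N_1$. Each maximal cone is now the direct sum of a smooth upper cone and a smooth lower cone, spanning subspaces $U$ and $U'$ as in (ii). Its multiplicity is the order of $Q(\ell)$, so it is at most $d$. Also, $\lambda'$ is $0$ or $1$ at each generator. By Lemma \ref{L:bounded}, further star subdivisions give a smooth fan, with the same upper cones, such that $\lambda' \le 7^d$ at all generators. A generator which is not upper has $\lambda \ge \ell$, hence $\nu \le 0$. At the upper generators $\nu=1$.

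\smallskip
(iv) {\it The hyperplane $\nu=0$.} Suppose that there is a two-dimensional cone with generators $u,w$ such that $\nu(u)=1$ and $\nu(w)<0$. Choose one with $\nu(w)$ minimal, say $\nu(w)=-c$, and subdivide at $u+w$. The fan remains smooth. Property (a) is preserved, since $\nu(u+w)=1-c \le 0$. The number of such cones with $\nu(w)=-c$ decreases, and none with a smaller value appears. So the process ends. At that point no cone has generators on both sides of the hyperplane $\nu=0$, which gives (b).
\end{proof}

\begin{voi}
\label{V:prooffans}
{\it Proof of Theorem \ref{T:fans}.} (i) There is a rational linear form $f$ on $V$ which is negative at the vectors of color $0$ and positive at the other nine vectors of section \ref{S:TF}. For instance, take $t_0-\varepsilon(t_1+t_2)$ on $V_0$, with $\varepsilon>0$ small, and $f(v)=1$. After multiplying $f$ by a small positive number we have
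\begin{equation}
\tag{1}
|f|<(\lambda+\lambda')/2
\end{equation}
at the thirteen vectors, hence on $|\Gamma| \setminus 0$. Then $\lambda'-f$ is negative at the vectors of color $2$ and positive at the others. Apply Proposition \ref{P:smooth} with $\eta<1$ so small that the same is true of $\nu-f$. These conditions on $f$ are open. So we may also assume that $f$ vanishes at no generator of $\wt\Gamma$ or $\wt\Gamma'$.

The functions
$$f, \qquad \lambda-f, \qquad \mu-f$$
color the generators of $\wt\Gamma$ and $\wt\Gamma'$. Indeed, by (1) an upper generator has $\lambda=0$ and $\mu=\lambda'>|f|$. Any other generator has $\mu=0$ and $\lambda' \le \lambda$, hence $\lambda>|f|$. So the color is $0$ if $f<0$. If $f>0$, the color is $1$ in the first case and $2$ in the second.

Consider the convex sets
$$U_1=\{\lambda<f\}, \qquad U_2=\{\mu<f\}, \qquad U_{12}=\{f>0\}.$$
They satisfy condition (i) of Lemma \ref{L:subdiv} in all four fans. Condition (ii) holds whenever the function defining $U_I$ is linear on the cones. This leaves only $U_2$, for the fans $\Gamma$ and $\Gamma'$. But a cone of one of these which meets $U_2$ contains a point where $\nu-f<0$, so it has a generator of color $2$. By Lemma \ref{L:subdiv} and Proposition \ref{P:linked}, $\wt\Gamma$ is linked and $\wt\Gamma'$ is not.

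\smallskip
(ii) Let $N=N_1 \oplus \bZ$, and transport $\wt\Gamma$ and $\wt\Gamma'$ to $N_{\bR}$ by the map $x \mapsto (x,\mu(x))$. By Proposition \ref{P:smooth} (b) we get smooth fans, with the same simplicial complexes as before and with a common support $P$. They are quasi-projective, since their toric varieties are $\bC^*$-bundles over the previous ones. From now on $\mu$ denotes the last coordinate, and $\lambda$, $f$ are pulled back to $N_{\bR}$. All three are linear forms.

By Lemma \ref{L:complete}, the two fans are subfans of smooth projective fans $\Sigma$ and $\Sigma'$, and there is a rational function $\psi \ge 0$, with zero set $P$, which is both $\Sigma$-linear and $\Sigma'$-linear. Define $R$ as in the statement of the theorem. Choose an integer $c$ such that $c\psi>|f|+|\lambda|+|\mu|$ on $R \setminus P$, and put
$$L_0=f-c\psi, \qquad L_1=\lambda-f+c\psi, \qquad L_2=\mu-f+c\psi.$$
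Then $\varphi=\lambda+\mu-f+c\psi$, so $L_1-\varphi=-\mu$ and $L_2-\varphi=-\lambda$ are linear. The $L_j$ color $R$. On $R \cap P$ the colors are those of (i), and the other elements of $R$ have color $0$. If all the generators of a cone of $\Sigma$ lie in $P$, then $\psi$ vanishes on this cone, so it belongs to $\wt\Gamma$. Hence $\Sigma_{12}=\wt\Gamma_{12}$, and likewise $\Sigma'_{12}=\wt\Gamma'_{12}$. This proves (d).

Finally, add to $f$ a small general element of $M_{\bQ}$. The colors of the elements of $R$ do not change, and the values of $\varphi$ on $R$ become distinct. After multiplying the $L_j$ by a sufficiently divisible positive integer, (a), (b) and (c) hold as well. \qed
\end{voi}

\section{The associated toric varieties}
\label{S:TV}

In this section and the next we fix data as in Theorem \ref{T:fans}. We regard $\Sigma$ and $\Sigma'$ as simplicial complexes on the set $R$. For each of them, some elements of $R$ are not vertices. The construction that follows is the simplicial wedge construction (see \cite{BBCG}), applied also at these unused elements.

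\begin{voi}
\label{V:wedge}
{\it The varieties $X$ and $X'$.} Put $n_{\rho}=\varphi(\rho)$ and
$$E=\{(\rho,i): \rho \in R,\ 1 \le i \le n_{\rho}\}.$$
The elements of $E$ with a given $\rho$ form the {\it block} of $\rho$. We write a point of $\bC^E$ as $x=(x_{\rho})_{\rho \in R}$, with $x_{\rho} \in \bC^{n_{\rho}}$. For a simplicial complex $\cK$ on $R$ we define an open set
$$Z(\cK)=\bigl\{x \in \bC^E: \{\rho: x_{\rho}=0\} \in \cK\bigr\}.$$
Let $\Lambda$ be the kernel of the natural surjection $\bZ^R \to N$. We embed $\bZ^R$ in $\bZ^E$ as the set of vectors which are constant on each block. Then $\wt N=\bZ^E/\Lambda$ is a lattice. Its dual $\wt M$ consists of those $a \in \bZ^E$ for which there is $u \in M$ with
\begin{equation}
\tag{1}
\sum_i a_{(\rho,i)}=u(\rho) \quad \text{for all } \rho \in R.
\end{equation}
The torus $G=\Lambda \otimes \bC^*$ acts on $\bC^E$, and we put
$$X=Z(\Sigma)/G, \qquad X'=Z(\Sigma')/G.$$
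\end{voi}

\begin{pro}
\label{P:X}
(a) $X$ and $X'$ are smooth projective toric varieties with lattice $\wt N$. The generators of either fan are the images of the basis vectors of $\bZ^E$.

(b) The classes of linearly equivalent invariant prime divisors are the blocks. Hence $X$ and $X'$ satisfy the hypotheses on rays and classes in Proposition \ref{P:rigid}.

(c) $X$ and $X'$ are $K$-equivalent.
\end{pro}

\begin{proof}
(a) Let $g_0$ be an integral strictly convex $\Sigma$-linear function. Define $g \in \bZ^R$ to be $g_0$ at the generators of $\Sigma$, and $g_0+1$ at the other elements of $R$. It determines a character of $G$. A point $x \in \bC^E$ is semistable for this character if and only if there is $m \in M_{\bQ}$ such that $g+m$ is non-negative on $R$ and vanishes on $\{\rho: x_{\rho}=0\}$. By strict convexity, this says that $x \in Z(\Sigma)$.

The action of $G$ on $Z(\Sigma)$ is free, because the generators of a cone of $\Sigma$ are part of a basis of $N$. The only $G$-invariant polynomials are the constants, because $\Sigma$ is complete. So $X$ is a smooth projective toric variety (\cite{CLS}, \S\S 14.1--14.3). Its cones are spanned by the subsets of $E$ such that the blocks which they contain entirely form a simplex of $\Sigma$. Since $n_{\rho} \ge 2$, each element of $E$ spans a ray. The same argument applies to $X'$.

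(b) Let $e \ne e'$ be in $E$, and let $a \in \bZ^E$ be $-1$ at $e$, $1$ at $e'$ and $0$ elsewhere. If $e$ and $e'$ are in the same block then $a \in \wt M$. If they are not, (1) of \ref{V:wedge} would require a non-zero $u \in M$ with $|u| \le 1$ on $R$. This is impossible, because $R$ contains the doubles of the generators of $\Sigma$. The last assertion follows from Theorem \ref{T:fans} (c).

(c) For $w \in \bR^E$ put $m_{\rho}=\min_i w_{(\rho,i)}$ and
$$A(w)=\sum_{\rho,i}\bigl(w_{(\rho,i)}-m_{\rho}\bigr)+\varphi\Bigl(\sum_{\rho} m_{\rho}\,\rho\Bigr).$$
This is invariant under translation by $\Lambda_{\bR}$, so it defines a function on $\wt N_{\bR}$. Suppose that $w \ge 0$ is supported on the generators of a cone of $X$. Then the elements $\rho$ with $m_{\rho}>0$ lie in a cone of $\Sigma$, on which $\varphi$ is linear. The last term is therefore $\sum m_{\rho}n_{\rho}$, and $A(w)=\sum_{e \in E} w_e$.

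Thus $A$ is linear on the cones of $X$ and equals $1$ at all generators. That is, $A$ is the piecewise linear function of the divisor $\sum D_e$, which is $-K_X$. Since $\varphi$ is also $\Sigma'$-linear, the same holds for $X'$. Hence $K_X$ and $K_{X'}$ have the same pull-back to the toric variety of any smooth projective common refinement of the two fans.
\end{proof}

\section{Polyvector fields}
\label{S:PF}

Here we compute a product in $\HT(X)$. We never use (d) of Theorem \ref{T:fans}, so everything applies equally to $X'$ and $\Sigma'$. The first two lemmas are versions of known formulas, for the cohomology of toric line bundles (\cite{EMS}) and for the cohomology ring of a moment-angle complex (Hochster, Baskakov; see \cite{BP}). We prove them in the form that we need. A related computation, for the bracket on $H^1(X,\cT_X)$, is made in \cite{IT}.

\begin{voi}
\label{V:type}
The algebra $H^*(Z(\cK),\cO)$ is graded by $\bZ^E$. We write $H(\cK)_b$ for its part of degree $b$. Given $I \subset R$, we say that $b \in \bZ^E$ has {\it type $I$} if $\{e: b_e<0\}$ is the union of the blocks of the elements of $I$. We denote by $\cK_I$ the full subcomplex of $\cK$ on $I$, and by $1_J \in \bZ^E$ the characteristic function of a subset $J \subset E$.
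\end{voi}

\begin{lem}
\label{L:coh}
If $b$ is not of type $I$ for any $I$, then $H(\cK)_b=0$. If $b$ has type $I$, then $H(\cK)_b \cong \wt H^*(\cK_I)$, with a shift of degrees depending only on $I$. These isomorphisms commute with restriction to subcomplexes of $\cK$, and with multiplication by monomials which do not change the type.
\end{lem}

\begin{proof}
Cover $Z(\cK)$ by the open sets
$$Z_{\sigma}=\prod_{\rho \in \sigma}\bC^{n_{\rho}} \times \prod_{\rho \notin \sigma}(\bC^{n_{\rho}} \setminus 0), \qquad \sigma \in \cK.$$
We have $Z_{\sigma} \cap Z_{\tau}=Z_{\sigma \cap \tau}$. For $n \ge 2$, the space $H^*(\bC^n \setminus 0,\cO)$ has a basis formed by the monomials with all exponents non-negative, in degree $0$, and those with all exponents negative, in degree $n-1$. By the K\"unneth formula, $H^*(Z_{\sigma},\cO)_b$ is zero unless $b$ has some type $I$ and $\sigma \cap I=\emptyset$. In that case it is one-dimensional, it lies in degree $\sum_{\rho \in I}(n_{\rho}-1)$, and it restricts isomorphically to $Z_{\emptyset}$.

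So for $b$ of type $I$ the spectral sequence of the covering has a single row. This row is the complex of alternating cochains on tuples $(\sigma_0,\ldots,\sigma_p)$ which vanish when $\sigma_0 \cap \cdots \cap \sigma_p \cap I \ne \emptyset$. It is the cochain complex of a full simplex, relative to the nerve of the covering of $\cK_I$ by the simplices $\sigma \cap I$. By the nerve theorem its $p$-th cohomology is $\wt H^{p-1}(\cK_I)$. Each of these identifications has the asserted compatibilities.
\end{proof}

Let $I_j \subset R$ be the set of elements of color $j$, and $I_{12}=I_1 \cup I_2$.

\begin{lem}
\label{L:prod}
Suppose that $b_1$, $b_2$ and $b_1+b_2$ have types $I_1$, $I_2$ and $I_{12}$. Then the product $H(\Sigma)_{b_1} \otimes H(\Sigma)_{b_2} \to H(\Sigma)_{b_1+b_2}$ is non-zero if and only if $\Sigma$ is linked.
\end{lem}

\begin{proof}
Let $\cK$ be the join of $\Sigma_1$, $\Sigma_2$ and the full simplex on $I_0$. It contains $\Sigma$. We have $Z(\cK)=Z^0 \times Z^1 \times Z^2$, where $Z^j$ involves the blocks of color $j$ and $Z^0$ is an affine space. On each factor, at least one of $b_1$, $b_2$ is non-negative. There it contributes just one monomial, and multiplication by this monomial does not change the type of the other degree. By Lemma \ref{L:coh} and the K\"unneth formula, the product
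$$H(\cK)_{b_1} \otimes H(\cK)_{b_2} \longrightarrow H(\cK)_{b_1+b_2}$$
is bijective. Again by Lemma \ref{L:coh}, restriction from $Z(\cK)$ to $Z(\Sigma)$ is bijective in the degrees $b_1$ and $b_2$. In degree $b_1+b_2$ it is the map $\wt H^*(\Sigma_1*\Sigma_2) \to \wt H^*(\Sigma_{12})$. Since restriction is multiplicative, the lemma follows.
\end{proof}

\begin{voi}
\label{V:fields}
We identify $\wt N_{\bC}$ with the space of invariant vector fields on $X$. Let $\partial_e$ be the field corresponding to $e \in E$. On an affine chart where $x_e$ is a coordinate, it is $x_e\,\partial/\partial x_e$. For $J \subset E$ put $\partial_J=\bigwedge_{e \in J}\partial_e$ (in some order) and $D_J=\sum_{e \in J}D_e$. As $\partial_J$ vanishes along $D_J$, multiplication by it is a map $\cO(D_J) \to \ext^*\cT_X$. The morphism $Z(\Sigma) \to X$ is a $G$-torsor, so for $a \in \wt M$ we have
\begin{equation}
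\tag{1}
H^*(X,\cO(D_J))_a=H(\Sigma)_{a+1_J}.
\end{equation}
For disjoint sets $J$ these identifications are compatible with products.

We say that $a \in \wt M$ is {\it adapted} to $I \subset R$ if:

\smallskip
(i) for $\rho \in I$, we have $a_{(\rho,1)} \le -2$ and $a_{(\rho,i)} \le -1$ for all $i$;

(ii) for $\rho \notin I$, we have $a_{(\rho,1)} \ge 0$ and $a_{(\rho,i)} \ge -1$ for all $i$.

\smallskip
\noindent In this case we put $B(a)=\{e \in E: a_e=-1\}$, and we let $J(a)$ be the set of $(\rho,i) \in B(a)$ with $\rho \notin I$. Note that the fields $\partial_{(\rho,i)}$ with $i \ge 2$ are linearly independent, since a relation among the $\partial_e$ is constant on each block. In particular the $\partial_e$ with $e \in B(a)$ are independent.
\end{voi}

\begin{lem}
\label{L:HT}
Let $a$ be adapted to $I$, and let $Y \subset \wt N_{\bC}$ be a complement to the span of the $\partial_e$, $e \in B(a)$. Then the map
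$$H^*(X,\cO(D_{J(a)}))_a \otimes \ext^*Y \longrightarrow \HT(X)_a, \qquad \gamma \otimes \beta \mapsto \gamma\,\partial_{J(a)} \wedge \beta,$$
is bijective.
\end{lem}

\begin{proof}
A polyvector field of weight $a$ on the torus can be written in a unique way as $\sum_{J \subset B(a)}\chi^a\,\partial_J \wedge \beta_J$, with $\beta_J \in \ext^*Y$. Consider the affine chart of a cone of $X$. A non-zero field $\chi^a\beta$ is regular there if and only if, for each generator $e$ of the cone, either $a_e \ge 0$, or $a_e=-1$ and $\beta$ is divisible by $\partial_e$. So the sum is regular if and only if $\chi^a$ is a section of $\cO(D_J)$ on the chart whenever $\beta_J \ne 0$. Hence the \v Cech complex splits, and
$$\HT(X)_a=\bigoplus_{J \subset B(a)}H^*(X,\cO(D_J))_a \otimes \ext^*Y.$$
The vector $a+1_J$ is negative at $(\rho,1)$ exactly when $\rho \in I$. So if it has a type, that type is $I$, and this forces $J=J(a)$. The other summands vanish, by Lemma \ref{L:coh} and (1) of \ref{V:fields}.
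\end{proof}

\begin{voi}
\label{V:weights}
{\it Two weights.} We shall attach to each $e \in E$ a triple of integers $(l_0(e),l_1(e),l_2(e))$ with sum $1$, in such a way that $l_k$ adds up to $L_k(\rho)$ on the block of $\rho$, for every $k$.

Let $\rho$ have color $j$, and let $k,k'$ be the other two colors. Then
$$2 \le 1-L_j(\rho) \le L_k(\rho)+L_{k'}(\rho).$$
So at the element $(\rho,1)$ we can choose the triple with
$$l_j=L_j(\rho), \qquad 1 \le l_k \le L_k(\rho), \qquad 1 \le l_{k'} \le L_{k'}(\rho).$$
The numbers $L_k(\rho)-l_k$ and $L_{k'}(\rho)-l_{k'}$ add up to $n_{\rho}-1$. We assign the $k$-th unit vector to $L_k(\rho)-l_k$ of the remaining elements of the block, and the $k'$-th unit vector to the rest. For $j \ne k$, let $E_{jk}$ be the set of those $(\rho,i)$, with $\rho$ of color $j$ and $i \ge 2$, which received the $k$-th unit vector.

Define $a_1=l_1-1$ and $a_2=l_2-1$ in $\bZ^E$. Their sums over the block of $\rho$ are $(L_1-\varphi)(\rho)$ and $(L_2-\varphi)(\rho)$. By Theorem \ref{T:fans} (a), both belong to $\wt M$. These weights depend only on the functions $L_j$, so they are the same for $X$ and $X'$.
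\end{voi}

\begin{thm}
\label{T:product}
The product $\HT(X)_{a_1} \cdot \HT(X)_{a_2}$ is non-zero if and only if $\Sigma$ is linked. The same holds for $X'$ and $\Sigma'$.
\end{thm}

\begin{proof}
Put $a=a_1+a_2=-1-l_0$. By construction, $a_1$, $a_2$ and $a$ are adapted to $I_1$, $I_2$ and $I_{12}$. Writing $J_1=J(a_1)$, $J_2=J(a_2)$ and $J=J(a)$, we have
$$J_1=E_{02} \cup E_{20}, \qquad J_2=E_{01} \cup E_{10},$$
$$J=E_{01} \cup E_{02}, \qquad B(a)=J \cup E_{12} \cup E_{21}.$$
Thus $J_1$ and $J_2$ are disjoint, and their union is the disjoint union of $J$ and $F=E_{10} \cup E_{20}$. On $F$ the weight $a$ has the value $-2$.

Let $b_1=a_1+1_{J_1}$ and $b_2=a_2+1_{J_2}$. They have types $I_1$ and $I_2$. Both $a+1_J$ and $b_1+b_2=a+1_J+1_F$ have type $I_{12}$. By Lemma \ref{L:prod}, the product
\begin{equation}
\tag{1}
H^*(X,\cO(D_{J_1}))_{a_1} \otimes H^*(X,\cO(D_{J_2}))_{a_2} \longrightarrow H^*(X,\cO(D_{J \cup F}))_a
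\end{equation}
is non-zero if and only if $\Sigma$ is linked. By Lemma \ref{L:coh}, the natural map
\begin{equation}
\tag{2}
H^*(X,\cO(D_J))_a \longrightarrow H^*(X,\cO(D_{J \cup F}))_a
\end{equation}
is bijective.

By Lemma \ref{L:HT}, the space $\HT(X)_{a_1} \cdot \HT(X)_{a_2}$ is spanned by the elements
$$(\gamma_1\,\partial_{J_1} \wedge \beta_1)\cdot(\gamma_2\,\partial_{J_2} \wedge \beta_2)=\pm(\gamma_1\gamma_2)\,\partial_{J \cup F} \wedge \beta_1 \wedge \beta_2,$$
where $\gamma_1\gamma_2$ is the product (1). If (1) is zero, they all vanish. Otherwise choose $\gamma_1,\gamma_2$ with $\gamma_1\gamma_2 \ne 0$, and $\beta_1=\beta_2=1$. Then $\gamma_1\gamma_2$ is the image under (2) of a class $\gamma \ne 0$, and the element above equals $\pm\gamma\,\partial_J \wedge \partial_F$. The set $F$ is disjoint from $B(a)$, and the fields $\partial_e$ with $e \in F \cup B(a)$ are independent. So in Lemma \ref{L:HT}, for the weight $a$, we can take $Y$ containing the $\partial_e$ with $e \in F$. That lemma then gives $\gamma\,\partial_J \wedge \partial_F \ne 0$.
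\end{proof}

\section{$K$-equivalence without derived equivalence}
\label{S:PM}

\begin{voi}
\label{V:main}
{\it Proof of Theorem \ref{T:main}.} The varieties $X$ and $X'$ of \ref{V:wedge} are smooth, projective and $K$-equivalent, by Proposition \ref{P:X}. By Theorems \ref{T:fans} (d) and \ref{T:product},
$$\HT(X)_{a_1} \cdot \HT(X)_{a_2} \ne 0, \qquad \HT(X')_{a_1} \cdot \HT(X')_{a_2}=0.$$
So there is no equivariant isomorphism of algebras $\HT(X) \cong \HT(X')$. By Proposition \ref{P:rigid}, $D(X)$ and $D(X')$ are not equivalent.

For the second assertion, take $k$ with $2^k \ge r$. Theorem \ref{T:fans} remains valid if the $L_j$ are multiplied by a positive integer. Using $k$ rapidly increasing multipliers we get pairs $(X_1,X'_1),\ldots,(X_k,X'_k)$ as above, such that all the blocks which occur have different sizes. Let $m$ be any integer at least as large as all these sizes. Consider the $2^k$ varieties
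$$Y=Y_1 \times \cdots \times Y_k \times \bP^m, \qquad Y_i \in \{X_i,X'_i\}.$$
They are pairwise $K$-equivalent, and any two of them satisfy the hypotheses on rays and classes in Proposition \ref{P:rigid}.

Regard the two weights of the $i$-th pair as weights for $Y$, trivial on the other factors. By the K\"unneth formula, the corresponding weight spaces of $\HT(Y)$ are those of $\HT(Y_i)$, tensored with an algebra with unit. So their product is non-zero if and only if $Y_i=X_i$. Hence no two of these varieties are derived equivalent. As $m$ varies we obtain all sufficiently large dimensions. \qed
\end{voi}

\begin{voi}
\label{V:kaw}
{\it On factorization into flops.} Theorem \ref{T:main} is incompatible with Theorem 5 and Corollary 6 of \cite{K3} (we use the numbering of the arXiv version). Their proof rests on Lemma 10 (2) there. It states that, for a toric $K$-equivalence $Y \dashrightarrow Y'$, the curve of a wall in the fan of $Y$ which is not a wall in the fan of $Y'$ has degree zero against $K_Y$. The reason given is that such a wall meets the interior of a maximal cone of $Y'$. But it may instead be covered by walls of $Y'$.

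For example, let $Y_0 \dashrightarrow Y'_0$ be a toric Atiyah flop of smooth projective threefolds, and put $Y=Y_0 \times \bP^1$, $Y'=Y'_0 \times \bP^1$. Let $y$ be a fixed point on the flopped curve of $Y_0$. The wall of the curve $\{y\} \times \bP^1$ does not belong to the fan of $Y'$, and $K_Y$ has degree $-2$ on this curve.

The factorization is also stated in \cite{CLW}, Theorem A.2. The proof given there starts from a common coarsening of the two fans on which the canonical class is piecewise linear. Such a fan need not exist, because the domains of linearity need not be convex.

The theorem that a single toric flop induces an equivalence (\cite{K2}; \cite{K3}, Theorem 1) is not affected. Together with Theorem \ref{T:main}, it shows that $X$ and $X'$ are not connected by a sequence of toric flops through projective $\bQ$-factorial varieties.
\end{voi}

\begin{voi}
\label{V:open}
Our varieties have large dimension, and we have not tried to estimate it. They are rational. So Theorem \ref{T:main} does not decide the conjecture for varieties with nef canonical class (for instance, Calabi--Yau varieties), nor for a single flop between smooth varieties.
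\end{voi}

\section{Appendix: Two lemmas on fans}
\label{S:A}

The first lemma is the usual toric resolution, with a bound on the new generators.

\begin{lem}
\label{L:bounded}
Let $\Gamma$ be a simplicial fan in a lattice of rank $n$, whose cones have multiplicity at most $d$. Let $g$ be a linear form with $0 \le g \le 1$ at the generators. Then there is a sequence of star subdivisions, leaving the smooth cones of $\Gamma$ unchanged, which leads to a smooth fan with $g \le n^d$ at all generators.
\end{lem}

\begin{proof}
A singular cone, with generators $w_i$, contains a primitive lattice vector $w=\sum c_iw_i$ with $0 \le c_i<1$. No smooth cone contains $w$. The star subdivision at $w$ replaces each maximal cone $\sigma$ containing $w$ by cones of multiplicity $c_i \cdot {\mathrm{mult}}(\sigma)$, for the indices with $c_i>0$. These are smaller than ${\mathrm{mult}}(\sigma)$. The largest value of $g$ at the generators of one of the new cones is at most $n$ times the corresponding number for $\sigma$. Repeat this until the fan is smooth. Each maximal cone of the result descends from a maximal cone of $\Gamma$ through fewer than $d$ replacements, which gives the bound.
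\end{proof}

The second lemma allows us to compactify two fans with the same support so that the boundaries are defined by the same function.

\begin{lem}
\label{L:complete}
Let $N$ be a lattice and $P \subset N_{\bR}$ a finite union of rational polyhedral cones. Let $\psi(x)$ be the distance from $x$ to $P$, for the maximum norm in some basis of $N$. Then every smooth quasi-projective fan $\Gamma$ with support $P$ is a subfan of a smooth projective fan $\Sigma$ such that $\psi$ is $\Sigma$-linear.
\end{lem}

\begin{proof}
(i) The function $\psi$ is continuous, and it is given by rational linear forms on the cones of some complete fan $\Omega$. Call a wall $\omega$ of $\Omega$ a {\it crease} if the forms on its two sides are different, and let $m_{\omega}$ be their difference. Then $\omega$ spans the hyperplane $m_{\omega}=0$.

If a crease $\omega$ contains a point $x$ of the relative interior of a cone $\sigma \in \Gamma$, then $m_{\omega}$ vanishes on $\sigma$. Indeed, near $x$ the set $P$ coincides with the union of the sets $\tau+\bR\sigma$, where $\tau$ runs over the cones of $\Gamma$ containing $\sigma$ and $\bR\sigma$ is the linear span. So near $x$ the function $\psi$ is invariant under small translations in $\bR\sigma$, and the forms on both sides of $\omega$ vanish on $\sigma$.

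\smallskip
(ii) By \cite{Su}, the toric variety $X_{\Gamma}$ has a projective toric compactification. Blowing up the boundary and normalizing, we get a projective fan $\Theta \supset \Gamma$ and an integral $\Theta$-linear function $\beta \ge 0$ whose zero set is $P$. Let $\tau$ be a maximal cone of $\Theta$ whose interior meets a crease $\omega$. By (i), $\tau \notin \Gamma$. So $\sigma=\tau \cap P$ is a proper face of $\tau$, it belongs to $\Gamma$, and $\beta>0$ on $\tau \setminus \sigma$. On $\tau$ we regard $\beta$ as a linear form.

Let $x$ be in the relative interior of $\omega \cap \sigma$, and let $\sigma_0$ be the face of $\sigma$ having $x$ in its relative interior. Then $\omega \cap \sigma \subset \sigma_0$, and $m_{\omega}$ vanishes on $\sigma_0$ by (i). The images of $\omega$ and $\sigma$ modulo $\bR\sigma_0$ meet only at $0$. For if $y \in \omega$ lies in $\sigma+\bR\sigma_0$, then $y+cx \in \omega \cap \sigma$ for large $c$, and so $y \in \bR\sigma_0$. The image of $\sigma$ contains no line. Hence there is a rational linear form $g$ with
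$$g=0 \ \text{on } \sigma_0, \qquad g>0 \ \text{on } \sigma \setminus \sigma_0, \qquad g \le 0 \ \text{on } \omega.$$
Multiplying $g$ by a large number and then subtracting $\beta$, we may assume that $g \ge |m_{\omega}|$ on $\sigma$, and that $g<0$ at the points of $\omega$ interior to $\tau$. Near such a point the function
$$\theta=\min(0,\ g+m_{\omega},\ g-m_{\omega})$$
equals $g-|m_{\omega}|$, so it is not linear there.

For large $c$ the three forms $c\beta$ and $c\beta+g \pm m_{\omega}$ are non-negative on $\tau$. A common integral multiple of them defines three monomials on the affine chart of $\tau$. The subscheme which they define does not meet $X_{\Gamma}$, because the first monomial does not vanish there. Let $C_{\tau,\omega}$ be its closure in $X_{\Theta}$. It is an invariant closed subscheme, disjoint from $X_{\Gamma}$.

\smallskip
(iii) Blow up the product of the ideals of all the $C_{\tau,\omega}$, normalize, and resolve by star subdivisions which leave the smooth cones unchanged. We get a smooth projective fan $\Sigma \supset \Gamma$ refining $\Theta$. For each pair $(\tau,\omega)$ the function $\theta$ is linear on the cones of $\Sigma$ contained in $\tau$, so the interior of such a maximal cone does not meet $\omega$. Thus no crease meets the interior of a maximal cone of $\Sigma$. The segment joining two general points of such a cone crosses only walls of $\Omega$ which are not creases. Therefore $\psi$ is linear on the cone.
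\end{proof}

\begin{thebibliography}{99}

\bibitem{BBCG} A. Bahri, M. Bendersky, F. R. Cohen and S. Gitler \emph{Operations on polyhedral products and a new topological construction of infinite families of toric manifolds}, Homology Homotopy Appl. 17, 137-160 (2015)

\bibitem{BFK} M. Ballard, D. Favero and L. Katzarkov \emph{Variation of geometric invariant theory quotients and derived categories}, J. Reine Angew. Math. 746, 235-303 (2019)

\bibitem{BO1} A. Bondal and D. Orlov \emph{Semiorthogonal decomposition for algebraic varieties}, preprint, arXiv:alg-geom/9506012

\bibitem{BO2} A. Bondal and D. Orlov \emph{Derived categories of coherent sheaves}, in \emph{Proceedings of the International Congress of Mathematicians}, Vol. II, Higher Education Press, Beijing, 47-56 (2002)

\bibitem{Br} T. Bridgeland \emph{Flops and derived categories}, Invent. Math. 147, 613-632 (2002)

\bibitem{BP} V. Buchstaber and T. Panov \emph{Toric topology}, Mathematical Surveys and Monographs 204, Amer. Math. Soc., Providence (2015)

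\bibitem{CV} D. Calaque and M. Van den Bergh \emph{Hochschild cohomology and Atiyah classes}, Adv. Math. 224, 1839-1889 (2010)

\bibitem{CLW} T.-C. Chen, H.-W. Lin and S.-S. Wang \emph{Fiber products under toric flops and flips}, arXiv:2411.12446

\bibitem{Cox} D. Cox \emph{The homogeneous coordinate ring of a toric variety}, J. Algebraic Geom. 4, 17-50 (1995)

\bibitem{CLS} D. Cox, J. Little and H. Schenck \emph{Toric varieties}, Graduate Studies in Mathematics 124, Amer. Math. Soc., Providence (2011)

\bibitem{DWZ} W. Donovan, C. Wang and N. Zhang \emph{D-equivalence conjecture for hyperk\"ahler varieties of generalized Kummer type}, preprint, arXiv:2611.04118

\bibitem{EMS} D. Eisenbud, M. Musta\c t\u a and M. Stillman \emph{Cohomology on toric varieties and local cohomology with monomial supports}, J. Symbolic Comput. 29, 583-600 (2000)

\bibitem{HL} D. Halpern-Leistner \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28, 871-912 (2015)

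\bibitem{Hu} D. Huybrechts \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, Oxford (2006)

\bibitem{IT} N. Ilten and C. Turo \emph{Deformations of smooth complete toric varieties: obstructions and the cup product}, Algebra Number Theory 14, 907-926 (2020)

\bibitem{K1} Y. Kawamata \emph{D-equivalence and K-equivalence}, J. Differential Geom. 61, 147-171 (2002)

\bibitem{K2} Y. Kawamata \emph{Log crepant birational maps and derived categories}, J. Math. Sci. Univ. Tokyo 12, 211-231 (2005)

\bibitem{K3} Y. Kawamata \emph{Derived categories of toric varieties III}, Eur. J. Math. 2, 196-207 (2016), arXiv:1412.8040

\bibitem{K4} Y. Kawamata \emph{Birational geometry and derived categories}, arXiv:1710.07370

\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat \emph{Toroidal embeddings I}, Lecture Notes in Mathematics 339, Springer, Berlin (1973)

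\bibitem{MSYZ} D. Maulik, J. Shen, Q. Yin and R. Zhang \emph{The D-equivalence conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, Invent. Math. 241 (2025)

\bibitem{Or} D. Orlov \emph{Derived categories of coherent sheaves and equivalences between them}, Russian Math. Surveys 58, 511-591 (2003)

\bibitem{PS} M. Popa and C. Schnell \emph{Derived invariance of the number of holomorphic 1-forms and vector fields}, Ann. Sci. \'Ecole Norm. Sup. 44, 527-536 (2011)

\bibitem{Ro} R. Rouquier \emph{Automorphismes, graduations et cat\'egories triangul\'ees}, J. Inst. Math. Jussieu 10, 713-751 (2011)

\bibitem{SS} M. Satriano and E. Sundbo \emph{K-equivalence and integral cohomology}, preprint, arXiv:2601.22085

\bibitem{Su} H. Sumihiro \emph{Equivariant completion}, J. Math. Kyoto Univ. 14, 1-28 (1974)

\bibitem{ZZ} N. Zhang and S. Zhang \emph{Counterexamples to the inequality part of the DK conjecture in every dimension at least three}, preprint, arXiv:2612.01502

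\end{thebibliography}
\end{document}
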